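\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\divi}{div}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definitionintro}[theoremintro]{Definition}
\newtheorem{construction}[proposition]{Construction}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\begin{document}

\title[Flenner's theorem in positive characteristic]
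{Flenner's restriction theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a semistable sheaf of rank $r$ on a normal projective variety of
dimension $n$ and degree $\delta$ in positive characteristic remains semistable
on a general hypersurface of degree $d$ as soon as
$(n-1)(d-1)\geq\delta\lfloor r^2/4\rfloor$. A bound depending on the sheaf only
through its rank was obtained by Flenner in characteristic zero, whereas the known
bounds for arbitrary rank in positive characteristic involve the discriminant.
The proof rests on a vanishing theorem for Frobenius pullbacks of syzygy bundles,
which is established on projective space and transported along a Noether
normalization. On smooth varieties we also obtain a bound of this kind for stability.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal projective variety of dimension $n\geq2$ over an algebraically
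closed field $k$, let $H$ be a very ample divisor, and put $\delta=H^n$. Mehta and
Ramanathan \cite{MR82} proved, for smooth $X$, that a semistable sheaf $E$ stays
semistable on a general hypersurface of large degree $d$. In characteristic zero,
Flenner (\cite{Fl}, \cite[Theorem 7.1.1]{HL}) showed that it suffices to have
\begin{equation}\label{flenner}
\frac{\binom{d+n}{n}-2}{d}>\delta\cdot\max\Big\{\frac{r^2-1}{4},\,1\Big\},
\qquad r=\rk E .
\end{equation}
The point of this bound is that the sheaf enters only through its rank.

Is there such a bound in characteristic $p>0$? To our knowledge this has remained
open, even for bundles of rank two on $\PP^2$. Flenner's proof uses the tensor
product theorem for semistable sheaves, and the fact that a map with zero
differential is constant. Both fail in characteristic $p$. So does the
Grauert--M\"ulich estimate on which the proof is modelled
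(Example~\ref{sharp}). We will show that the theorem is nevertheless true, with a
bound which does not depend on $p$.

Let us fix the terminology.

\begin{definitionintro}
The \emph{slope} of a nonzero torsion-free sheaf $E$ on $X$ is
$\mu(E)=c_1(E)\cdot H^{n-1}/\rk E$. The sheaf is \emph{semistable}
(resp.\ \emph{stable}) if $\mu(S)\leq\mu(E)$ (resp.\ $\mu(S)<\mu(E)$) for all
subsheaves $S$ with $0<\rk S<\rk E$. In characteristic $p$ it is \emph{strongly
semistable} if all its Frobenius pullbacks, taken modulo torsion, are semistable.
A property holds for a \emph{general} complete intersection of type
$(d_1,\ldots,d_c)$ if it holds for $V(f_1,\ldots,f_c)$ with $(f_1,\ldots,f_c)$ in a
dense open subset of $\prod_iH^0(X,\cO_X(d_i))$.
\end{definitionintro}

Effective restriction theorems in positive characteristic have a long history.
Maruyama \cite{Ma} showed that a general hyperplane section will do if $r<n$. Rank
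two was treated by Noma \cite{No} and Hein \cite{He}. For arbitrary rank, Langer
\cite[Theorem 5.2 and Corollary 5.4]{La04} gave a bound which is linear in the
discriminant $\Delta(E)$, and in \cite{La10} he lowered it to roughly the $n$-th
root of the discriminant. For the extension of the linear bound to normal varieties
see \cite{La22,La26}. Balaji and Koll\'ar \cite{BK} found a bound for stability on
surfaces which involves only the rank, but it presupposes semistability on a general
curve of the polarizing linear system. Our main result removes the discriminant
altogether.

\begin{theoremintro}\label{mainintro}
Let $k$ have characteristic $p>0$ and let $E$ be a torsion-free sheaf of rank
$r\geq2$ on $X$. Put
\[
\kappa=\Big\lfloor\frac{r^2}{4}\Big\rfloor,\qquad
d_0=1+\Big\lceil\frac{\delta\kappa}{n-1}\Big\rceil .
\]
\begin{enumerate}
\item[(a)] Let $1\leq c\leq n-1$ and $d_1,\ldots,d_c\geq d_0$. On a general complete
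intersection $Y$ of type $(d_1,\ldots,d_c)$, the Harder--Narasimhan filtration of
$E$ restricts to the Harder--Narasimhan filtration of $E|_Y$. In particular, if $E$
is semistable, then so is $E|_Y$.
\item[(b)] If $X$ is smooth and $E$ is stable, then $E|_Y$ is stable for a general
hypersurface $Y$ of any degree $d\geq(2\kappa+3)d_0$.
\end{enumerate}
\end{theoremintro}

The guiding idea comes from the work of Brenner and Fischbacher-Weitz \cite{BFW} on
generic bounds for tight closure. They prove a cohomological vanishing statement for
syzygy bundles on projective space by ``cohomology hopping'', carry it along a
Noether normalization to all Frobenius pullbacks at once, and conclude by
semicontinuity. The resulting bounds are uniform because no slope is ever estimated.
We apply this scheme to the syzygy bundle which is the relative tangent bundle of the
universal complete intersection. The proof of part (a) runs as follows.

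\begin{enumerate}
\item[1.] Let $M$ be the syzygy bundle of all forms of degrees $d_1,\ldots,d_{n-1}$
on $\PP^n$. Cohomology hopping shows that low tensor powers of $M^\vee$, twisted by
$\cO(-1)$, have no sections on the total space of $M$. Since Frobenius pushforwards
of line bundles split, the same holds for every Frobenius pullback of $M$
(Proposition~\ref{frobvanishing}).
\item[2.] A Noether normalization transports this to the corresponding bundle $\cM$
on $X$. Consequently, on the total space of $F^{e*}\cM$, the pullback of $F^{e*}\cM$
has no quotient of small rank and negative degree, whatever $e$ is
(Corollary~\ref{quotients}).
\item[3.] If a destabilizing subbundle $S$ on the generic curve does not come from
$X$, then for some $j$ it has a nonzero second fundamental form
$F^{j*}\cM\otimes S\to Q$, where $Q$ is the quotient by $S$ (Lemma~\ref{sff}).
\item[4.] If the Harder--Narasimhan factors of $S$ and $Q$ are strongly semistable,
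this contradicts Step~2 (Lemma~\ref{strongcase}).
\item[5.] In general $\sHom(S,Q)$ may have subbundles of positive degree. We get
around this by filtering the second fundamental form as a Kronecker module
(Proposition~\ref{weakcase}).
\item[6.] Semicontinuity leads from the generic curve to general complete
intersections (Theorem~\ref{main}).
\end{enumerate}

The use of the second fundamental form and of a finite projection is as in \cite{Fl},
and for descent along the relative Frobenius in this context compare \cite{Ein}.
Step~5 is in the spirit of the proofs of tensor product theorems by optimal
filtrations \cite{RR,To}. Part (b) combines part (a) with a version of
\cite[Theorem 2]{BK}.

For example, in every characteristic a semistable sheaf of rank two on $\PP^2$ is
semistable on a general conic, and one of rank three is semistable on a general
cubic. Both statements are sharp. On surfaces our bound is asymptotically half of
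\eqref{flenner}, while for $n\geq3$ and large rank it is weaker than
\eqref{flenner} (Section~\ref{examples}).

\section{Cohomological vanishing for syzygy bundles on projective space}

From now on $k$ has characteristic $p>0$, and $F$ denotes the absolute Frobenius. In
Sections 1--4 we fix positive integers $d_1,\ldots,d_{n-1}$ and put
\[
d=\min_i d_i,\qquad b=(n-1)(d-1).
\]
On $P=\PP^n$ let $W_i=H^0(P,\cO(d_i))$, and define syzygy bundles by
\begin{equation}\label{syz}
0\longrightarrow M_i\longrightarrow W_i\otimes\cO\longrightarrow\cO(d_i)
\longrightarrow0,\qquad M=\bigoplus_{i=1}^{n-1}M_i .
\end{equation}
For a vector bundle $N$ we abbreviate
$N^{l,m}=(N^\vee)^{\otimes l}\otimes\Sym^m(N^\vee)$. The \emph{total space} of $N$ is
$\Spec\Sym(N^\vee)$. Thus $\bigoplus_mH^0(N^{l,m})$ is the space of sections of the
pullback of $(N^\vee)^{\otimes l}$ to the total space.

\begin{lemma}[Cohomology hopping]\label{hopping}
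Let $\cT$ be a tensor product of $l\geq0$ factors taken from $M_1,\ldots,M_{n-1}$.
Then $H^j(P,\cT(t))=0$ whenever
\[
j\geq1,\qquad t\geq-n,\qquad t+(j-1)d\geq l-j .
\]
\end{lemma}

\begin{proof}
We use induction on $l$, the case $l=0$ being clear. By \eqref{syz} each $M_i$ is
$1$-regular. Regularity is subadditive for tensor products of vector bundles on
$\PP^n$ (see \cite[Proposition 1.8.9]{Laz}; the proof, by linear resolutions, works
in any characteristic). So $\cT$ is $l$-regular, which settles $j=1$. For $j\geq2$
write $\cT=M_i\otimes\cT'$. Then \eqref{syz} gives the exact sequence
\[
H^{j-1}(\cT'(t+d_i))\longrightarrow H^j(\cT(t))\longrightarrow
W_i\otimes H^j(\cT'(t)).
\]
Both outer terms vanish by induction. For the left one, note that
$t+d_i+(j-2)d\geq l-j=(l-1)-(j-1)$.
\end{proof}

\begin{lemma}\label{curvevanishing}
Let $B\subset P$ be a smooth complete intersection curve of type
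$(d_1,\ldots,d_{n-1})$. For $0\leq l\leq b$ and $\alpha\geq1$ we have
$H^0(B,(M^\vee)^{\otimes l}(-\alpha)|_B)=0$.
\end{lemma}

\begin{proof}
By Serre duality we have to show that $H^1(B,\cT(\sum_id_i-n-1+\alpha)|_B)=0$ for
$\cT$ as in Lemma~\ref{hopping}. By the Koszul resolution of $\cO_B$ it is enough
that $H^{1+s}(P,\cT(t_I))=0$ for each subset $I\subseteq\{1,\ldots,n-1\}$, where
$s=|I|$ and $t_I=\sum_{i\notin I}d_i-n-1+\alpha$. We have
$t_I\geq(n-1-s)d-n\geq-n$ and
\[
t_I+sd\geq(n-1)d-n=b-1\geq l-(1+s).
\]
So Lemma~\ref{hopping} applies.
\end{proof}

The next statement is uniform in $e$, although the slope of $F^{e*}M^\vee$ tends to
infinity.

\begin{proposition}[Vanishing for all Frobenius pullbacks]\label{frobvanishing}
For $0\leq l\leq b$, $\alpha\geq1$ and all $e,m\geq0$ we have
\[
H^0\big(P,F^{e*}(M^{l,m})\otimes\cO(-\alpha)\big)=0 .
\]
\end{proposition}

\begin{proof}
Let $e=0$. The total space of $M$ is the incidence variety
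$\{(x,f):f_1(x)=\cdots=f_{n-1}(x)=0\}\subset P\times\prod_iW_i$. It is integral, and
the smooth fibers of its projection to $\prod_iW_i$ cover a dense subset. By
Lemma~\ref{curvevanishing}, every section of the pullback of
$(M^\vee)^{\otimes l}(-\alpha)$ vanishes on these fibers, so it is zero.

For arbitrary $e$, the group in question is
$H^0(P,M^{l,m}\otimes F^e_*\cO(-\alpha))$ by the projection formula. The polynomial
ring is free over its subring of $p^e$-th powers, so $F^e_*\cO(-\alpha)$ is a direct
sum of line bundles $\cO(-\beta)$. It has no global sections, so every $\beta$ is at
least $1$. The case $e=0$ finishes the proof.
\end{proof}

\section{From projective space to an arbitrary variety}

On $X$ we consider the syzygy bundle $\cM$ defined by
\[
0\longrightarrow\cM\longrightarrow\bigoplus_{i=1}^{n-1}H^0(X,\cO_X(d_i))\otimes\cO_X
\longrightarrow\bigoplus_{i=1}^{n-1}\cO_X(d_i)\longrightarrow0 .
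\]
For a Weil divisor $A$ on $X$ put $\deg A=A\cdot H^{n-1}$. Recall that pullback
identifies the divisor class group of a normal variety with that of the total space
of any vector bundle on it.

\begin{proposition}[Transfer along a Noether normalization]\label{transfer}
Let $l\delta\leq b$ and let $A$ be a Weil divisor on $X$ with $\deg A>0$. Then
$\Hom(\cO_X(A),F^{e*}\cM^{l,m})=0$ for all $e,m\geq0$.
\end{proposition}

\begin{proof}
A general linear projection is a finite separable morphism $\pi:X\to P$ of degree
$\delta$ with $\pi^*\cO(1)=\cO_X(1)$. The inclusions $W_i\subseteq H^0(X,\cO_X(d_i))$
exhibit $\pi^*M$ as a subbundle of $\cM$ with trivial quotient bundle. Hence
$\cM^{l,m}$ has a filtration by subbundles whose factors are direct sums of bundles
$\pi^*M^{l',m'}$ with $l'\leq l$ and $m'\leq m$. It therefore suffices to prove the
statement with $\pi^*M$ in place of $\cM$.

Let $T$ be the total space of $F^{e*}M$, and let $N$ be the pullback of
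$F^{e*}M^\vee$ to $T$. We identify $\Cl(T)=\Cl(P)=\mathbb Z$. Let $X'$ be any normal
variety which is finite and surjective over $P$, and put $T'=T\times_PX'$. Define
the degree of a Weil divisor on $T'$ as the class of its pushforward to $T$. This
degree is invariant under linear equivalence and under automorphisms over $T$. Under
pullback along a further finite cover it is multiplied by the degree of the cover.
For $X'=X$, the pullback of $A$ has degree $\deg A$. Moreover,
\begin{equation}\label{effective}
\text{effective divisors on $T'$ have nonnegative degree,}
\end{equation}
since Proposition~\ref{frobvanishing} with $l=0$ says this for $T$.

A nonzero rational section $\sigma$ of a vector bundle on $T'$ has a divisor
$\divi\sigma$. Its coefficient at a prime divisor is the least order of a coordinate
of $\sigma$ in a local frame. We write $\deg\sigma$ for its degree. This number does
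not change when $\sigma$ is multiplied by a nonzero rational function.

Suppose that there is a nonzero map $\cO_X(A)\to\pi^*F^{e*}M^{l,m}$. The image of the
rational section $1$ is a rational section $\sigma$ of $N^{\otimes l}$ on
$T\times_PX$, and $\divi\sigma$ is at least the pullback of $A$. So $\deg\sigma>0$ by
\eqref{effective}.

Now let $X'$ be the normalization of $X$ in the Galois closure of $k(X)/k(P)$. Then
$k(T')/k(T)$ is Galois, and $\sigma$ has at most $\delta$ conjugates, all of positive
degree. Choose among them a basis $\sigma_1,\ldots,\sigma_u$ of their span over
$k(T')$, and put $\omega=\sigma_1\wedge\cdots\wedge\sigma_u$. We have
$\divi\omega\geq\sum_i\divi\sigma_i$, so $\deg\omega>0$ by \eqref{effective}. The
span is Galois invariant and hence defined over $k(T)$. Therefore $\omega$ is a
rational multiple of a rational section $\omega_0$ of $\bigwedge^u(N^{\otimes l})$ on
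$T$, and $\alpha=\deg\omega_0$ is a positive integer. This gives a nonzero regular
section of $\bigwedge^u(N^{\otimes l})(-\alpha)$ on $T$.

In every characteristic, antisymmetrization embeds $\bigwedge^u(N^{\otimes l})$ into
$N^{\otimes lu}$. Since $lu\leq l\delta\leq b$, this contradicts
Proposition~\ref{frobvanishing}.
\end{proof}

Let $\rho_e:Z_e\to X$ be the total space of $F^{e*}\cM$, and put
\[
\cM_e=\rho_e^*F^{e*}\cM,\qquad\text{so that}\qquad\Omega_{Z_e/X}=\cM_e^\vee .
\]

\begin{corollary}\label{quotients}
Let $I$ be a torsion-free quotient of $\cM_e$ of rank $l\geq1$, where $l\delta\leq b$.
If $c_1(I)=\rho_e^*A$, then $\deg A\geq0$.
\end{corollary}

\begin{proof}
Dualizing the nonzero map $\cM_e^{\otimes l}\to(\bigwedge^lI)^{\vee\vee}$ gives a
nonzero map $\rho_e^*\cO_X(-A)\to(\cM_e^\vee)^{\otimes l}$. By adjunction we get a
nonzero map $\cO_X(-A)\to\bigoplus_mF^{e*}\cM^{l,m}$. Now apply
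Proposition~\ref{transfer}.
\end{proof}

\section{The generic curve and descent along Frobenius}

We will use three known facts about vector bundles on smooth projective curves. We
say that the Harder--Narasimhan filtration of a bundle is \emph{strong} if its
factors are strongly semistable. The largest and smallest slopes of the factors are
denoted by $\mu_{\max}$ and $\mu_{\min}$.
\begin{enumerate}
\item[(F1)] The Harder--Narasimhan filtration commutes with arbitrary extensions of
the base field \cite[Theorem 1.3.7]{HL}.
\item[(F2)] For every bundle $G$ and all $a\gg0$, the Harder--Narasimhan filtration
of $F^{a*}G$ is strong \cite[Theorem 2.7]{La04}.
\item[(F3)] Tensor products of strongly semistable bundles are strongly semistable
\cite[Theorem 3.23]{RR}.
\end{enumerate}

\begin{construction}\label{levels}
Let $K=k(X)$, and let $t_1,\ldots,t_N$ be a basis of the generic stalk of $\cM^\vee$.
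For $e\leq e'$ the relative Frobenius over $X$ is a finite flat morphism
$Z_e\to Z_{e'}$. These morphisms identify the function field of $Z_e$ with
\[
L_e=K(t_1^{p^e},\ldots,t_N^{p^e})\subseteq L_0 .
\]
We put $Z_\infty=X$ and $L_\infty=K=\bigcap_eL_e$. By a \emph{sheaf of level $e$}, for
$0\leq e\leq\infty$, we mean a torsion-free coherent sheaf on $Z_e$. Subspaces of its
generic stalk correspond to saturated subsheaves.

Let $\Aff=\prod_iH^0(X,\cO_X(d_i))$. Then $Z_0\subset X\times\Aff$ is the universal
complete intersection. Let $C$ be the geometric generic fiber of $Z_0\to\Aff$. By
Bertini's theorem it is a smooth connected projective curve over $\overline{k(\Aff)}$.
The maps $C\to Z_0\to Z_e$ are flat, and the image of $C$ consists of points of
codimension at most one. Since $Z_e$ is normal, a sheaf $G$ of level $e$ pulls back
to a vector bundle $G_C$ on $C$, and $G\mapsto G_C$ is exact. If $c_1(G)$ is the
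pullback of a divisor class $A$ on $X$, then
\begin{equation}\label{degree}
\deg G_C=d_1\cdots d_{n-1}\cdot\deg A .
\end{equation}

Finally, for finite $e$ we have $Z_{e+a}=Z_e\times_{X,F^a}X$. Let
$\psi:Z_{e+a}\to Z_e$ be the projection. The composite $Z_e\to Z_{e+a}\to Z_e$ is the
$a$-th absolute Frobenius. For $G$ of level $e$, let $G^{(a)}$ be $\psi^*G$ modulo
torsion. This is a sheaf of level $e+a$, and
\[
(G^{(a)})_C=F^{a*}(G_C),\qquad\cM_e^{(a)}=\cM_{e+a}.
\]
On generic stalks, $G\mapsto G^{(a)}$ is base change along the finite purely
inseparable field extension $L_e\to L_{e+a}$, $h\mapsto h^{p^a}$.
\end{construction}

\begin{lemma}[The second fundamental form]\label{sff}
Let $G$ be a sheaf of level $e\leq\infty$, and let $U$ be a term of the
Harder--Narasimhan filtration of $G_C$. Suppose that $U$ is not of the form $G'_C$
for a saturated subsheaf $G'\subseteq G$. Then there are an integer $j<e$, sheaves
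$S,Q$ of level $j$ with $S_C=U$ and $Q_C=G_C/U$, and a nonzero homomorphism
$\tau:\cM_j\otimes S\to Q$.
\end{lemma}

\begin{proof}
By (F1), $U$ is defined over $k(\Aff)$. So it is given by a subspace of
$G_\xi\otimes_{L_e}L_0$, where $G_\xi$ is the generic stalk. Fix a basis of $G_\xi$
and describe this subspace by a matrix in reduced row echelon form. By assumption,
some entry is not in $L_e$. Since $\bigcap_jL_j=K$, there is a largest integer $j$
such that all entries lie in $L_j$, and $j<e$.

Let $\widetilde G$ be the pullback of $G$ to $Z_j$. The matrix defines a saturated
subsheaf $S\subseteq\widetilde G$ with $S_C=U$. Put $Q=\widetilde G/S$. The sheaf
$\widetilde G$ is pulled back from $Z_{j+1}$, and
$\Omega_{Z_j/Z_{j+1}}=\Omega_{Z_j/X}=\cM_j^\vee$. So there is a canonical connection
$\nabla:\widetilde G\to\widetilde G\otimes\cM_j^\vee$ which kills the sections of
$G$. The induced map $S\to Q\otimes\cM_j^\vee$ is $\cO_{Z_j}$-linear and defines
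$\tau$.

Suppose that $\tau=0$. Then the derivative of any row of the matrix with respect to
any of the variables $t_i^{p^j}$ lies in the row space. It has zeros in the pivot
columns, so it vanishes. Hence all entries lie in $L_{j+1}$, contrary to the choice
of $j$.
\end{proof}

For the rest of this section and in Section~\ref{kronecker} we fix $r\geq2$, put
$\kappa=\lfloor r^2/4\rfloor$, and assume that
\begin{equation}\label{hyp}
\delta\kappa\leq b,\qquad\text{that is,}\qquad d_1,\ldots,d_{n-1}\geq d_0 .
\end{equation}

\begin{lemma}\label{strongcase}
Let $S,Q$ be nonzero sheaves of level $j<\infty$ with $\rk S+\rk Q\leq r$. Suppose
that $\mu_{\min}(S_C)>\mu_{\max}(Q_C)$, and that the Harder--Narasimhan filtrations of
$S_C$ and $Q_C$ are strong. Then $\Hom(\cM_j\otimes S,Q)=0$.
\end{lemma}

\begin{proof}
Let $I$ be the image of a nonzero map $\cM_j\to\sHom(S,Q)$. It is torsion-free of
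rank at most $\rk S\cdot\rk Q\leq\kappa$. So $\deg I_C\geq0$ by
Corollary~\ref{quotients} and \eqref{degree}. On the other hand, $I_C$ is a subsheaf
of $\sHom(S_C,Q_C)$. By (F3) this bundle has a filtration with semistable factors of
negative slope. Hence $\deg I_C<0$, a contradiction.
\end{proof}

\begin{corollary}\label{strongdescent}
Let $G$ be a sheaf of level $e$ and of rank at most $r$. If the Harder--Narasimhan
filtration of $G_C$ is strong, then it is induced by a filtration of $G$ by saturated
subsheaves.
\end{corollary}

\begin{proof}
Otherwise Lemma~\ref{sff} produces a map which is excluded by
Lemma~\ref{strongcase}.
\end{proof}

\section{Kronecker modules and the restriction theorem}\label{kronecker}

It remains to remove the word ``strong'' from Lemma~\ref{strongcase}. Pulling back by
Frobenius is not enough, since this can destroy the inequality between the slopes. We
first cut $\tau$ into pieces with a property that does survive Frobenius.

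A \emph{Kronecker module} over a field $L$ is a pair $(V,V')$ of finite-dimensional
vector spaces together with linear maps $\tau_1,\ldots,\tau_N:V\to V'$. These form an
abelian category. The slope of a nonzero module is
\[
\theta=\frac{\dim V}{\dim V+\dim V'},
\]
and the module is \emph{semistable} if no nonzero submodule has larger slope. As
usual, every module has a unique Harder--Narasimhan filtration, whose factors are
semistable of strictly decreasing slopes. The following fact is standard.

\begin{lemma}\label{basechange}
A semistable Kronecker module stays semistable after a finite purely inseparable
field extension $L'/L$.
\end{lemma}

\begin{proof}
We may assume that $[L':L]=p$. Let $\partial$ be a derivation of $L'$ with kernel
$L$. It acts on the extended module $\mathcal K$ and commutes with the $\tau_i$. Let
$\mathcal N$ be the first term of the Harder--Narasimhan filtration of $\mathcal K$.
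Then $\partial$ induces an $L'$-linear morphism of Kronecker modules
$\mathcal N\to\mathcal K/\mathcal N$, which is zero for reasons of slope. So
$\mathcal N$ is stable under $\partial$. By the echelon form argument used in
Lemma~\ref{sff}, it is defined over $L$. Hence $\mathcal N=\mathcal K$.
\end{proof}

Let $S,Q$ be sheaves of level $j<\infty$. After a basis of the generic stalk of
$\cM_j$ has been chosen, a map $\tau:\cM_j\otimes S\to Q$ makes the generic stalks of
$S$ and $Q$ into a Kronecker module over $L_j$. Its submodules correspond to pairs of
saturated subsheaves $S'\subseteq S$, $Q'\subseteq Q$ with
$\tau(\cM_j\otimes S')\subseteq Q'$.

\begin{lemma}\label{semistablepiece}
Suppose that $S$ and $Q$ are nonzero, that $\rk S+\rk Q\leq r$, and that the
Kronecker module of $\tau$ is semistable. Then $\mu(S_C)\leq\mu(Q_C)$.
\end{lemma}

\begin{proof}
Replacing $S,Q,j$ by $S^{(a)},Q^{(a)},j+a$ multiplies both slopes by $p^a$. By
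Lemma~\ref{basechange} the Kronecker module remains semistable. So by (F2) we may
assume that the Harder--Narasimhan filtrations of $S_C$ and $Q_C$ are strong.

By Corollary~\ref{strongdescent}, for each real number $\lambda$ there is a saturated
subsheaf $S^\lambda\subseteq S$ which induces the part of the filtration of $S_C$
with slopes $\geq\lambda$. Define $Q^\lambda\subseteq Q$ in the same way. By
Lemma~\ref{strongcase} the induced map $\cM_j\otimes S^\lambda\to Q/Q^\lambda$ is
zero. So $(S^\lambda,Q^\lambda)$ defines a submodule, and semistability gives
\[
\frac{\rk S^\lambda}{\rk S}\leq\frac{\rk Q^\lambda}{\rk Q}\qquad\text{for all }\lambda .
\]
For $\lambda_0$ below all slopes which occur, we have
\[
\mu(S_C)=\lambda_0+\int_{\lambda_0}^\infty\frac{\rk S^\lambda}{\rk S}\,d\lambda ,
\]
and likewise for $Q$. The claim follows.
\end{proof}

\begin{proposition}\label{weakcase}
Let $S,Q$ be nonzero sheaves of level $j<\infty$ with $\rk S+\rk Q\leq r$. If
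$\mu_{\min}(S_C)>\mu_{\max}(Q_C)$, then $\Hom(\cM_j\otimes S,Q)=0$.
\end{proposition}

\begin{proof}
Suppose that $\tau:\cM_j\otimes S\to Q$ is nonzero. Divide $S$ by the largest
subsheaf on which $\tau$ vanishes, which is saturated, and replace $Q$ by the
saturation of the image of $\tau$. The hypotheses are preserved. Now the Kronecker
module has no nonzero submodule of the form $(V,0)$ and no nonzero quotient of the
form $(0,V')$. So all its Harder--Narasimhan slopes lie strictly between $0$ and $1$.

Let $(S_i,Q_i)$, $i=0,\ldots,h$, be the saturated subsheaves given by its
Harder--Narasimhan filtration. Let $s_i$ and $s_i'$ be the ranks of $S_i/S_{i-1}$ and
$Q_i/Q_{i-1}$. These are positive, and the numbers $w_i=s_i'/s_i$ are increasing. Put
$w_0=0$ and $\nu=\mu_{\min}(S_C)$, and set
\[
x_i=\deg(S_i/S_{i-1})_C-\nu s_i,\qquad y_i=\deg(Q_i/Q_{i-1})_C-\nu s_i' .
\]
Lemma~\ref{semistablepiece}, applied to the $i$-th factor, gives $y_i\geq w_ix_i$.
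Since $(S/S_{i-1})_C$ is a quotient of $S_C$, we have $x_i+\cdots+x_h\geq0$ for all
$i$. Summation by parts yields
\[
\deg Q_C-\nu\rk Q=\sum_iy_i\geq\sum_iw_ix_i
=\sum_i(w_i-w_{i-1})(x_i+\cdots+x_h)\geq0 .
\]
Thus $\mu(Q_C)\geq\nu$, which contradicts $\mu_{\max}(Q_C)<\nu$.
\end{proof}

We can now prove part (a) of Theorem~\ref{mainintro}.

\begin{theorem}\label{main}
Let $E$ be a torsion-free sheaf of rank $r\geq2$ on $X$, let $1\leq c\leq n-1$, and
suppose that
\[
(n-1)(d_i-1)\geq\delta\lfloor r^2/4\rfloor\qquad\text{for }i=1,\ldots,c .
\]
Then the Harder--Narasimhan filtration of $E$ restricts to that of $E|_Y$ on a
general complete intersection $Y$ of type $(d_1,\ldots,d_c)$.
\end{theorem}

\begin{proof}
Put $d_i=d_0$ for $c<i\leq n-1$, so that \eqref{hyp} holds. Let $G$ be a
Harder--Narasimhan factor of $E$, regarded as a sheaf of level $\infty$. By
Lemma~\ref{sff} and Proposition~\ref{weakcase}, every term of the Harder--Narasimhan
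filtration of $G_C$ comes from a saturated subsheaf of $G$. Since $G$ is semistable,
\eqref{degree} shows that $G_C$ is semistable.

Semistability is open in flat families \cite[Proposition 2.3.1]{HL}. So there is a
dense open set $\mathcal U\subseteq\Aff$ whose points define smooth curves on which
all the factors $G$ are locally free and semistable. Let $(f_1,\ldots,f_c)$ be
general. Then $Y=V(f_1,\ldots,f_c)$ is a normal variety, and the filtration of $E$
restricts to a filtration of $E|_Y$ with torsion-free factors $G|_Y$ of decreasing
slopes. Moreover, $(f_1,\ldots,f_c)$ lies in the image of $\mathcal U$. Hence $G|_Y$
is semistable on a general complete intersection curve of type
$(d_{c+1},\ldots,d_{n-1})$ in $Y$. A destabilizing subsheaf of $G|_Y$ would
destabilize on such a curve, so $G|_Y$ is semistable.
\end{proof}

\begin{remark}\label{charzero}
Theorem~\ref{main} also holds in characteristic zero, where the proof is shorter.
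Only the levels $0$ and $\infty$ occur, and Lemma~\ref{sff} holds with $j=0$. The
proof of Lemma~\ref{strongcase} then applies to all $S$ and $Q$, because tensor
products of semistable bundles are semistable.
\end{remark}

\section{A bound for stable sheaves}

To pass from semistability to stability we degenerate to reducible curves. The next
proposition is essentially \cite[Theorem 2]{BK}. We include a proof because we need
components of different degrees and incomplete linear systems. A pure sheaf on a
reducible polarized curve is \emph{stable} if the ratio of Euler characteristic to
multiplicity is strictly smaller for every nonzero proper subsheaf.

\begin{proposition}\label{reducible}
Let $(\Sigma,H)$ be a smooth polarized projective surface, let $G$ be a stable vector
bundle of rank $r\geq2$ on $\Sigma$, and let $m=2\kappa+3$. For $i=1,\ldots,m$ let
$V_i\subseteq|a_iH|$ be a very ample linear system on whose general member $G$ is
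semistable. Let $C_i\in V_i$ be independent generic members, defined over an
algebraically closed extension of $k$. Then $G$ is stable on the nodal curve
$D=C_1+\cdots+C_m$.
\end{proposition}

\begin{proof}
Fix $0<s<r$. Call a subbundle of $G|_{C_i}$ \emph{admissible} if it has rank $s$ and
the same slope as $G|_{C_i}$. By semistability, the admissible subbundles are exactly
the points of a projective Quot scheme. A map between semistable bundles of equal
slope has constant rank. So two admissible subbundles which agree at one point are
equal. Call a tuple of admissible subbundles on $C_1,\ldots,C_j$ \emph{matched} if
its members agree at all intersection points of these curves.

We first show that there is no matched tuple for $j=m$. Let $k_j$ be the algebraic
closure of $k(C_1,\ldots,C_j)$. Let $\Gamma_j$ be the set of admissible subbundles on
$C_1$ which extend to a matched tuple on $C_1,\ldots,C_j$. It is a closed subset of
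the Quot scheme, defined over $k_j$, and $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$.
Taking the fiber at a point injects $\Gamma_1$ into a Grassmannian, so
$\dim\Gamma_1\leq s(r-s)\leq\kappa$. It therefore suffices to show that
$\dim\Gamma_{j+2}<\dim\Gamma_j$ whenever $\Gamma_j$ is not empty.

Suppose not. Then $\Gamma_{j+2}$ contains an irreducible component of $\Gamma_j$, and
hence a subbundle $S_1$ defined over $k_j$. Write $B=C_{j+1}$ and $B'=C_{j+2}$, and
let $S_B,S_{B'}$ be the members of a matched tuple extending $S_1$. Each of them is
determined by $S_1$. So $S_B$ is defined over $\Omega=\overline{k_j(B)}$, and
$S_{B'}$ is defined over $\overline{k_j(B')}$.

Let $y\in B\cap B'$. Then $(y,B,B')$ is a generic point, over $k_j$, of the
irreducible variety of such triples. Thus $K'=k_j(y)$ is the function field of
$\Sigma$ over $k_j$, and $B$ and $B'$ are algebraically independent over $K'$. It
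follows that the subspace $S_B(y)=S_{B'}(y)$ of $G(y)$ is defined over
$\overline{K'}$. It is also defined over $\Omega(y)$, the function field of $B$.

Now $K'$ is algebraically closed in $\Omega(y)$. Indeed, $\Omega(y)$ contains no
nontrivial separable algebraic extension of $K'$, because the preimage of $B$ in a
finite cover of $\Sigma$ is irreducible \cite[Th\'eor\`eme 6.3]{Jo}. And if $h\in K'$
is not a $p$-th power, then $dh\neq0$. As $V_{j+1}$ separates tangent vectors, $dh$
does not vanish on $B$, so $h$ is not a $p$-th power in $\Omega(y)$. Hence $S_B(y)$
is defined over $K'$. It gives a saturated subsheaf of $G_{k_j}$ which restricts to
$S_B$ and so has slope $\mu(G)$. This contradicts stability, which is preserved by
extensions of algebraically closed fields.

Now let $S\subseteq G|_D$ be a nonzero subsheaf. Let $S_i\subseteq G|_{C_i}$ be the
saturation of its image, of rank $s_i$. Then $S$ is contained in the kernel of the
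difference map $\bigoplus_iS_i\to\bigoplus_xG(x)$, where $x$ runs through the nodes,
and the quotient has finite length. At a node $x\in C_i\cap C_{i'}$ the image of the
difference map is $S_i(x)+S_{i'}(x)$, of dimension at least $(s_i+s_{i'})/2$. Using
$\deg S_i\leq s_ia_i\mu(G)$ and adjunction, we obtain
\[
\chi(S)\leq\sum_i\Big(\chi(S_i)-\frac{s_i}{2}\,C_i\cdot(D-C_i)\Big)
\leq\Big(\sum_is_ia_i\Big)\Big(\mu(G)-\frac12H\cdot(K_\Sigma+D)\Big).
\]
The multiplicity of $S$ is $H^2\sum_is_ia_i$, and equality holds for $S=G|_D$. In
general, equality forces $S$ to be the whole kernel, and the $S_i$ to have the slope
of $G|_{C_i}$ and to agree at all nodes. In particular they have a common rank. By
the first part this rank is $r$, so $S=G|_D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainintro}(b)]
We may assume that $E$ is reflexive. By \cite{MR84}, a stable sheaf on a smooth
projective variety is stable on a general complete intersection curve of sufficiently
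high degrees. So there are $e_2,\ldots,e_{n-1}\geq d_0$ such that $E$ is stable on a
general complete intersection surface $\Sigma$ of type $(e_2,\ldots,e_{n-1})$. For
$n=2$ we take $\Sigma=X$. The surface $\Sigma$ is smooth, and $E$ is locally free
along it. The numbers $e_i$ depend on $E$, but they will not enter the bound.

Put $m=2\kappa+3$ and write $d=a_1+\cdots+a_m$ with all $a_i\geq d_0$. Let $V_i$ be
the linear system cut out on $\Sigma$ by $|a_iH|$. Since $\Sigma$ is general,
Theorem~\ref{main} shows that $E$ is semistable on a general member of $V_i$. By
Proposition~\ref{reducible}, $E$ is geometrically stable on some complete
intersection curve of type $(d,e_2,\ldots,e_{n-1})$. Geometric stability is open in
flat families \cite[Proposition 2.3.1]{HL}, so $E$ is stable on a general curve of
this type. As at the end of the proof of Theorem~\ref{main}, it follows that $E|_Y$
is stable for a general $Y\in|dH|$.
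\end{proof}

A general $Y$ is again smooth, of degree $d\delta$. So part (b) can be iterated. It
gives stability on complete intersection curves whose degrees depend only on $r$, $n$
and $\delta$.

\section{Examples and comparison of the bounds}\label{examples}

We first show that the dependence on the rank cannot be avoided.

\begin{example}\label{sharp}
Let $\ell\subset\PP^2$ be a line, let $r\geq2$, and consider the Lazarsfeld--Mukai
type bundle
\[
0\longrightarrow E\longrightarrow H^0(\ell,\cO_\ell(r-1))\otimes\cO_{\PP^2}
\longrightarrow\cO_\ell(r-1)\longrightarrow0 .
\]
It has rank $r$, degree $-1$, and no global sections. A nonzero subsheaf of $E$ of
degree $\geq0$ would be a subsheaf of degree $0$ of a trivial bundle. Its reflexive
hull would then be trivial and would give a section of $E$. So all nonzero subsheaves
have degree $\leq-1$, and $E$ is stable.

Let $B=V(f)$ be a smooth curve of degree $d\leq r-1$ different from $\ell$. A nonzero
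multiple of $f|_\ell$ of degree $r-1$ vanishes on $B\cap\ell$, so it defines a nonzero
section of $E|_B$. Since $\deg E|_B=-d$, the restriction is not semistable. Hence any
bound on $\PP^2$ is at least $r$, and Theorem~\ref{main} is sharp for $r=2$ and $r=3$.

The bundles $F^{e*}E$ are semistable by \cite[Theorem 2.1]{MR83}, and
\[
\mu_{\max}(F^{e*}E|_B)-\mu(F^{e*}E|_B)\geq p^ed/r .
\]
So in degrees below $r$ the instability of the restriction has no bound in terms of
the rank. This is the failure of the Grauert--M\"ulich estimate mentioned in the
introduction.
\end{example}

\begin{example}
For $X=\PP^2$ the following table lists the smallest degree allowed by each bound.

\medskip
\begin{center}
\begin{tabular}{l|llllll|l}
$r$ & 2 & 3 & 4 & 5 & 6 & 10 & $r\to\infty$\\
\hline
Flenner, characteristic $0$ & 2 & 3 & 5 & 10 & 15 & 47 & $\sim r^2/2$\\
Theorem~\ref{main}, any characteristic & 2 & 3 & 5 & 7 & 10 & 26 & $\sim r^2/4$\\
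Necessary by Example~\ref{sharp} & 2 & 3 & 4 & 5 & 6 & 10 & $r$
\end{tabular}
\end{center}
\medskip
\end{example}

\begin{remark}[Frobenius pullbacks]
Frobenius pullback preserves the rank, so the bounds of Theorem~\ref{mainintro} apply
to all $F^{e*}E$ simultaneously. If all of these are semistable, or if $X$ is smooth
and all of them are stable, then the same holds on the hypersurfaces in a countable
intersection of dense open sets. For restriction theorems for strong semistability
with bounds involving the discriminant, under hypotheses on the cotangent bundle, see
\cite{La10,Tr}. One cannot ask for all smooth hypersurfaces here, by \cite{Br}.
\end{remark}

\begin{remark}[Asymptotic behavior for $r\to\infty$]
For fixed $X$ our bound grows like $r^2$, whereas \eqref{flenner} grows like
$r^{2/(n-1)}$. We have not obtained the latter rate in positive characteristic when
$n\geq3$. The numerical input of our proof is the range $l\leq b$ in
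Proposition~\ref{frobvanishing}, and any enlargement of this range improves
Theorem~\ref{main} accordingly. On $\PP^2$ we do not know where the optimal bound
lies between $r$ and $\lfloor r^2/4\rfloor+1$.
\end{remark}

\end{document}
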